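# Absolute continuity of the density of states of the one-dimensional Anderson–Bernoulli model at weak disorder

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every bounded nonconstant single-site law, including Bernoulli laws, and every sufficiently small coupling $\lambda$, the density of states measure of the one-dimensional Anderson model is absolutely continuous on the whole real line. Its density lies in $L^p$ with $p=\exp(\lambda^{-1/4})$. There is no arithmetic condition on $\lambda$, and no energies are excluded.

## 1. Introduction

Let $\mu$ be a probability measure on $[-1,1]$ that is not a point mass, and let $(v_j)$ be i.i.d. with law $\mu$. Consider
$$(Hu)_j=u_{j+1}+u_{j-1}+\lambda v_ju_j\qquad\text{on }\ell^2(\mathbb Z).$$
Let $H_n$ be its Dirichlet restriction to $\{1,\dots,n\}$. The integrated density of states is the continuous function
$$\mathcal N(E)=\lim_{n\to\infty}\tfrac1n\,\mathbb E\,\#\{\text{eigenvalues of }H_n\text{ below }E\}.$$

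### Previous results

The function $\mathcal N$ is always Hölder continuous [LP, CKM, SVW]. It is $C^\infty$ if $\mu(I)\le C|I|^\kappa$ for all intervals $I$ and some $\kappa>0$ [B1]. Laws with atoms behave differently: for Bernoulli laws at large coupling, $d\mathcal N$ is singular [MM]; see also [ST, CKM].

At small coupling, $\mathcal N$ is conjectured to be Lipschitz, and increasingly smooth as $\lambda\to0$ [B1, B2]. The best results I know are these.

* Bourgain [B1] proved, for the symmetric Bernoulli law, that the Hölder exponent tends to $1$ as $\lambda\to0$, away from the energies $0,\pm2$.
* Hart and Virág [HV] obtained the exponent $1-C\lambda$ for bounded laws, on compact subsets of $(-2,2)\setminus\{0\}$.
* Bourgain [B2] proved $C^k$ regularity on compact subsets of $(-2,2)$ for the symmetric Bernoulli law and a countable set of couplings. These are small algebraic numbers with controlled degree and height and a large Galois conjugate.

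The first two results do not exclude a singular part. To my knowledge, absolute continuity for the Bernoulli model was not known for almost every small $\lambda$, or for any transcendental $\lambda$.

### The new result

Put $J=[-2-2\lambda,2+2\lambda]$, which contains the spectrum in its interior. Let $\nu_E$ be the Furstenberg (stationary) measure of the transfer matrices at energy $E$, on the projective line $\mathbb T=\mathbb R/\pi\mathbb Z$.

**Theorem.** *There is $\lambda_0(\mu)>0$ such that the following hold for every $0<\lambda<\lambda_0$, with $p=\exp(\lambda^{-1/4})$.*

*(a) $\mathcal N$ is absolutely continuous on $\mathbb R$, and $\mathcal N'\in L^p(\mathbb R)$.*

*(b) $\nu_E$ has a density $f_E$ for all $E\in J$ outside a set of Hausdorff dimension at most $1-\lambda^{38}$. The function $(E,\theta)\mapsto f_E(\theta)$ belongs to $L^{2p}(J\times\mathbb T)$.*

Three consequences follow at once.

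* $\mathcal N$ is globally Hölder with exponent $1-\exp(-\lambda^{-1/4})$.
* By the Thouless formula and the $L^p$ boundedness of the Hilbert transform, the Lyapunov exponent has a weak derivative in $L^p$.
* Han [H, Theorem 1.1] proved Poisson statistics for the linearly rescaled eigenvalues at every interior energy with $0<\mathcal N'(E)<\infty$. At weak disorder this hypothesis holds for $d\mathcal N$-almost every $E$.

I do not prove the stronger conjecture that $\mathcal N'$ is bounded or smooth.

### Method

The starting point is the key idea of Bourget, Moreno Flores and Taarabt [BMT], which builds on [CKM]: control negative moments $\mathbb E|T_nw|^{-s}$ of transfer matrices by expanding in Prüfer coordinates over blocks. They use small $s$ to prove localization for decaying potentials. Here the idea is carried to the critical exponent $s=2$, where the negative moment is a probability density. The proof has three steps.

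1. The critical moment grows at a rate that is exponentially small in a power of $1/\lambda$ (§3). So the phase $X$ has dimension extremely close to one.
2. Given $X$, the energy derivative $Y=\partial_EX$ retains dimension at least a power of $\lambda$ (§§4–6). This gain exceeds the loss in step 1, so $(X,Y)$ has dimension greater than one.
3. Changing the energy by $s$ replaces $X$ by approximately $X+sY$. A projection argument then gives absolute continuity (§§7–8).

Step 3 uses Kaufman's Fourier method [K], in the spirit of the work on Bernoulli convolutions [So, PS].

## 2. Notation

Throughout, $\lambda$ is small in terms of $\mu$. Positive constants $c,C$ depend only on $\mu$, while $C_\lambda$ may also depend on $\lambda$. None depends on $E\in J$.

Integrals on $\mathbb T$ use normalized Lebesgue measure, and $d$ is the usual distance. Identify $\theta\in\mathbb T$ with the direction of $e_\theta=(\sin\theta,\cos\theta)$. Set
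$$A_v=\begin{pmatrix}E-\lambda v&-1\\1&0\end{pmatrix},\qquad T_n=A_{v_n}\cdots A_{v_1}.$$
The projective action $g_v$ of $A_v$ satisfies
$$\tan g_v\theta=E-\lambda v-\cot\theta,\qquad g_v'(\theta)=|A_ve_\theta|^{-2}\in[e^{-2},e^2],$$
$$\partial_Eg_v\theta=\cos^2(g_v\theta)=g_v'(\theta)\sin^2\theta.\tag{2.1}$$

Densities evolve under the positive, integral-preserving operator
$$Lf=\mathbb E\big[(g_v^{-1})'\,f\circ g_v^{-1}\big].$$
Thus $L^n1(\theta)=\mathbb E|T_n^{-1}e_\theta|^{-2}$. Swapping the two coordinates conjugates $A_v$ to $A_v^{-1}$, so it conjugates the law of $T_n$ to that of $T_n^{-1}$. In particular,
$$\sup_\theta\mathbb E|T_ne_\theta|^{-2}=\|L^n1\|_\infty.\tag{2.2}$$

## 3. The critical negative moment

Put $\eta=\exp(-2\lambda^{-1/4})$.

**Proposition 1.** *For each $E\in J$ there is a smooth positive probability density $h$ such that:*

*(i) $Lh\le e^\eta h$;*

*(ii) $h$, $1/h$ and $|h'|$ are at most $\exp(\lambda^{-1/2})$;*

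*(iii) $h\ge\lambda$ on an arc of length $\lambda^{0.97}$.*

By (i) and (ii),
$$\|L^n1\|_\infty\le\exp(2\lambda^{-1/2}+\eta n).\tag{3.1}$$

**Proof.**

*Step 1: Prüfer coordinates valid up to the band edges.* Set
$$N=\lfloor\lambda^{-1/3}\rfloor,\quad \rho=\max\{|1-E^2/4|^{1/2},\,1/N\},\quad \varepsilon=\lambda/\rho,\quad M=\lfloor\varepsilon^{-1}N^{-1/10}\rfloor.$$
Then $\rho\le1$, $\varepsilon N^2\le1$ and $N\le M\le1/\lambda$. In the coordinates $(w_1,\,(Ew_1/2-w_2)/\rho)$, the matrix $A_v$ becomes $F(\mathrm{Id}+\varepsilon vO)$, where
$$F=\begin{pmatrix}E/2&\rho\\(E^2/4-1)/\rho&E/2\end{pmatrix},\qquad O=\begin{pmatrix}0&0\\-1&0\end{pmatrix}.$$
We can write $F=\pm(\mathrm{Id}+\Gamma)$ with $\|\Gamma\|\le2\rho$. If $\rho>1/N$, then $|E|<2$ and $F$ is a rotation. So in all cases $\|F^j\|\le e^2$ for $|j|\le N$.

We claim that
$$\sum_{j=0}^{N-1}(F^jw)_1^2\ge cN|w|^2.\tag{3.2}$$
If $\rho>1/10$, let $l=1$. Otherwise let $l=\lfloor1/(10\rho)\rfloor$, so that $l\rho\in[1/20,1/10]$ and
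$$\|(\mathrm{Id}+\Gamma)^l-\mathrm{Id}-l\Gamma\|\le4(l\rho)^2\le0.4\,l\rho.$$
In both cases $l\le N/10$ and $|(F^l)_{12}|\ge c$. Hence $z_1^2+(F^lz)_1^2\ge c|z|^2$ for all $z\in\mathbb R^2$. Summing over $z=F^jw$ with $0\le j\le N/2$ proves (3.2).

*Step 2: one block creates almost no high frequencies.* Let $\vartheta$ be the angle in the new coordinates. Let $\mathcal L$ be the operator $L^N$ acting on densities in $\vartheta$. Let $\Pi$ be the Fourier projection onto the span of $e^{2il\vartheta}$, $|l|\le M$. We show that
$$\|(1-\Pi)\mathcal Lf\|_\infty\le\tfrac{\eta}{10}\|f\|_1\qquad\text{whenever }f=\Pi f.\tag{3.3}$$

The block matrix is $G(v_1,\dots,v_N)$, where, as an ordered product,
$$G(z)=F^N\prod_{j=N}^{1}\big(\mathrm{Id}+\varepsilon z_jF^{1-j}OF^{j-1}\big).$$
Let $\Theta(z)$ be the angle of $G(z)e_\vartheta$. The Fourier matrix of $\mathcal L$ is
$$a_{kl}=\int e^{2il\vartheta}\,\mathbb Ee^{-2ik\Theta(v)}\,d\vartheta.$$
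Fix $|l|\le M$.

Since $\|G(v)\|\le C$, its inverse acts on $\zeta=e^{2i\vartheta}$ by a disc automorphism $b$ with $|b(0)|\le1-c$. The push-forward of $\zeta^l$ is $b^l\cdot\zeta b'/b$. This is holomorphic and bounded by $C^{M+1}$ on a fixed annulus around the unit circle. So $|a_{kl}|\le C^{M+1}e^{-c|k|}$, and for a large constant $C_1$,
$$\sum_{|k|>C_1M}|a_{kl}|\le e^{-M}.\tag{3.4}$$

Now let $M<|k|\le C_1M$ and fix $\vartheta$. On the complex polydisc $\max|z_j|<3$ we have $\|G(z)-F^N\|\le C\varepsilon N$, which is small. Therefore a local lift of $\Theta$ extends holomorphically to this polydisc, and
$$\Big|\Theta(z)-\Theta(0)-\varepsilon\sum_jb_jz_j\Big|\le C\varepsilon^2N^2,\qquad |b_j|=\frac{(F^{j-1}e_\vartheta)_1^2}{|F^Ne_\vartheta|^2},$$
with real $b_j$. Since $|k|\varepsilon^2N^2\le C$, we obtain
$$e^{-2ik\Theta(z)}=e^{i\xi\cdot z}\,\Psi(z),\qquad \xi_j=-2k\varepsilon b_j,$$
where $\Psi$ is holomorphic and bounded by $C$.

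We have $|\xi_j|\le CN^{-1/10}$, so
$$q_j:=1-|\mathbb Ee^{i\xi_jv_j}|^2\ge c\xi_j^2.$$
By (3.2) and Cauchy–Schwarz, $\sum b_j^2\ge cN$. Hence $\Xi:=\sum q_j\ge cN^{4/5}$.

Let $\Psi_D$ be the Taylor polynomial of $\Psi$ of total degree $D=\lfloor\Xi/2\rfloor$. Cauchy's estimate for the one-variable function $\zeta\mapsto\Psi(\zeta v)$ gives $|\Psi-\Psi_D|\le C2^{-D}$ on $[-1,1]^N$.

Write $e^{i\xi_jv_j}=\alpha_j+\beta_j$, where $\alpha_j$ is the mean, so that $\mathbb E|\beta_j|^2=q_j$. The terms of the Hoeffding decomposition
$$e^{i\xi\cdot v}=\sum_{S\subset\{1,\dots,N\}}\ \prod_{j\notin S}\alpha_j\prod_{j\in S}\beta_j$$
are orthogonal. A term with $|S|>D$ integrates to zero against $\Psi_D$, because each monomial omits a variable in $S$. The sum of the other terms has squared $L^2$ norm
$$\sum_{|S|\le D}\ \prod_{j\notin S}(1-q_j)\prod_{j\in S}q_j\le2^D\prod_j(1-q_j/2)\le(2/e)^{\Xi/2}.$$
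Consequently $|a_{kl}|\le Ce^{-cN^{4/5}}$.

Together with (3.4), this bounds the left side of (3.3) by $CM^2e^{-cN^{4/5}}\|f\|_1$. Since $N^{4/5}\ge c\lambda^{-4/15}$ and $4/15>1/4$, (3.3) follows.

*Step 3: a supersolution.* By (3.3), $\Pi\mathcal L$ has $L^1$ operator norm at most $1+\eta/10$ on the range of $\Pi$. Thus
$$h_1=\sum_{j\ge0}(e^{-\eta}\Pi\mathcal L)^j1$$
is a real trigonometric polynomial with $\|h_1\|_1\le2/\eta$. Using (3.3) again,
$$h_1=1+e^{-\eta}\Pi\mathcal Lh_1\ge\tfrac12+e^{-\eta}\mathcal Lh_1.$$
Iteration gives $h_1\ge\frac12+e^{-\eta j}\mathcal L^jh_1$, and the last term tends to zero in $L^1$. So $h_1\ge1/2$.

The probability density $h_2=h_1/\int h_1$ satisfies $\mathcal Lh_2\le e^\eta h_2$ and $\eta/4\le h_2\le2M+1$. Bernstein's inequality gives $\|h_2'\|_\infty\le2M\|h_2\|_\infty$. Hence $h_2\ge1/2$ on an arc of length $c/M$ around its maximum.

The change of variable between $\vartheta$ and $\theta$ has derivative between $c\rho$ and $C/\rho$ in absolute value. So $h_2$ corresponds to a density $h_0$ in $\theta$ with
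$$L^Nh_0\le e^\eta h_0,\qquad h_0\ge c\rho\eta,\qquad\|h_0\|_{C^1}\le\lambda^{-C}.$$
Moreover $h_0\ge c\rho$ on an arc of length $c\rho/M\ge c\lambda^{29/30}$.

Let $h$ be the normalization of $\sum_{j=0}^{N-1}e^{-\eta j/N}L^jh_0$. Then $Lh\le e^{\eta/N}h$, $h\ge h_0/N$ and $\|h\|_{C^1}\le C^N\lambda^{-C}$. These bounds give (i)–(iii). ∎

## 4. Uniform contraction

Put $\kappa_n=\exp(1/\lambda-\lambda^3n)$, so that $\sum_{n\ge0}\kappa_n\le e^{2/\lambda}$.

**Lemma 2.** *For all $E\in J$, $\theta\in\mathbb T$ and $n\ge0$, we have $\mathbb E|T_ne_\theta|^{-1}\le\kappa_n$.*

**Proof.** We first prove a spectral gap of the kind found in [SVW]. Let $U(A)\varphi=((A^{-1})')^{1/2}\varphi\circ A^{-1}$ be the unitary representation of $SL_2(\mathbb R)$ on $L^2(\mathbb T)$. Write $A_v=K_{E-\lambda v}W$, where
$$K_a=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad W=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
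The operator $B=\mathbb EU(K_{-\lambda v})$ is a normal contraction commuting with $U(K_E)$. Hence $\|\mathbb EU(T_2)\|=\|BU(W)B\|$.

Suppose this norm exceeds $1-\alpha$. Choose a unit vector $\varphi_0$ such that $\psi=B\varphi_0$ satisfies $\|BU(W)\psi\|\ge1-\alpha$. Then $\|\psi\|\ge1-\alpha$ and $\|B\psi\|=\|B^*\psi\|\ge\|\psi\|^2\ge1-2\alpha$. So for both $\varphi=\psi$ and $\varphi=U(W)\psi$,
$$\tfrac12\mathbb E\|U(K_{\lambda(v_1-v_2)})\varphi-\varphi\|^2=\|\varphi\|^2-\|B\varphi\|^2\le4\alpha.$$
Therefore $\|U(K_s)\varphi-\varphi\|\le C\sqrt\alpha$ for some $|s|\ge c\lambda$. Taking a multiple of $s$, we find $a\ge2$ with
$$\|U(K_{-ja})\varphi-\varphi\|\le C\sqrt\alpha/\lambda,\qquad j=1,\dots,9.$$

The nine sets $\{|\tan\theta-ja|<1\}$ are disjoint, so $\varphi$ has norm at most $1/3$ on one of them. Its norm on $\{|\tan\theta|<1\}$ is then at most $1/3+C\sqrt\alpha/\lambda$. Since $W$ exchanges this set with its complement, up to endpoints, we get $1-\alpha\le2/3+C\sqrt\alpha/\lambda$. Thus $\alpha\ge c\lambda^2$.

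It follows that, with $r=e^{-c\lambda^2n}$ for a suitable $c$,
$$\mathbb E\|T_n\|^{-1}\le\langle1,\mathbb EU(T_n)1\rangle\le Cr^3.$$
In particular, $\mathbb P(\|T_n\|\le r^{-2})\le Cr$.

Next let $\phi$ be an independent uniform angle. Given $T_n$, we have $|T_n^{-1}e_\phi|\ge\|T_n\|/2$ with probability at least $2/3$. If also $|T_ne_\theta|\le r\|T_n\|$, then the sine of the angle between $T_n^{-1}e_\phi$ and $e_\theta$ is
$$\frac{|\det(e_\phi,T_ne_\theta)|}{|T_n^{-1}e_\phi|}\le2r.$$
The direction of $T_n^{-1}e_\phi$ has density at most $\|L^n1\|_\infty$. So $\mathbb P(|T_ne_\theta|\le r\|T_n\|)\le Cr\|L^n1\|_\infty$.

Combining the two bounds gives $\mathbb P(|T_ne_\theta|\le1/r)\le Cr\|L^n1\|_\infty$. By Cauchy–Schwarz, (2.2) and (3.1),
$$\mathbb E|T_ne_\theta|^{-1}\le r+Cr^{1/2}\|L^n1\|_\infty\le\kappa_n.\qquad∎$$

For $T\in SL_2(\mathbb R)$ we have $\sin d(T\theta,T\theta')=\sin d(\theta,\theta')/(|Te_\theta||Te_{\theta'}|)$. Lemma 2 and Cauchy–Schwarz therefore give
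$$\mathbb E\,d(T_n\theta,T_n\theta')^{1/2}\le C\kappa_n\,d(\theta,\theta')^{1/2}.\tag{4.1}$$
So the stationary measure $\nu_E$ is unique. From any initial law, the law after $n$ steps is within $C\kappa_n$ of $\nu_E$ in the Wasserstein distance $W_1$. In particular, $\nu_E$ is weakly continuous in $E$.

## 5. The phase does not determine its energy derivative

Fix $E\in J$. Let $X_0$ have density $h$ and be independent of the potential. Put $\mathcal F_j=\sigma(X_0,v_1,\dots,v_j)$, and define
$$X_j=g_{v_j}X_{j-1},\qquad D_{i,j}=\prod_{l=i+1}^jg_{v_l}'(X_{l-1}),\qquad Y_j=\sum_{i=1}^jD_{i,j}\cos^2X_i.$$
Thus $Y_j=\partial_EX_j$ with $X_0$ held fixed. By (2.1),
$$Y_j=D_{j-1,j}Y_{j-1}+\cos^2X_j,\qquad \frac{Y_j}{\cos^2X_j}=1+\frac{Y_{j-1}}{\sin^2X_{j-1}}.\tag{5.1}$$
For $j\ge2$ we have $Y_{j-1}\ge\cos^2X_{j-1}$, and hence $Y_j\ge D_{j-1,j}\ge e^{-2}$. Lemma 2 gives
$$\mathbb E[D_{i,j}^{1/2}\mid\mathcal F_i]\le\kappa_{j-i},\qquad\mathbb EY_j^{1/2}\le e^{2/\lambda}.\tag{5.2}$$

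Put $\tau=\lambda^{10}$.

**Lemma 3.** *There is $n\in\{\lceil\lambda^{-5}\rceil,\lceil\lambda^{-5}\rceil+1\}$ such that every Borel function $\sigma:\mathbb T\to\mathbb R$ satisfies*
$$\mathbb P(|Y_n-\sigma(X_n)|>\tau)\ge\tau.$$

**Proof.** Suppose not, and let $n=\lceil\lambda^{-5}\rceil$. Then there are functions $\sigma$ and $\tilde\sigma$ that predict $Y_n$ from $X_n$, and $Y_{n+1}$ from $X_{n+1}$, to within $\tau$ with failure probability less than $\tau$. By (5.2) we may truncate $\sigma$ to take values in $[e^{-2},e^{6/\lambda}]$, with failure probability at most $2\tau$. We will show that the vector field $\sigma\,\partial_\theta$ is almost invariant under two different shears, and that this is impossible.

*A good arc.* Since $L^{n-1}h\le e^{\eta n}h$, the law of $X_{n-1}$ is within $\tau$ of $h$ in total variation. Also $d(g_v\theta,g_0\theta)\le\lambda$. Let $I_0$ be the arc in Proposition 1(iii). Then $\bigcap_{|v|\le1}g_vI_0$ contains an arc $I$ of length $\ell=\lambda^{0.98}$ at distance at least $\ell$ from $\{0,\pi/2\}$. For every $|v|\le1$ and Borel $Z\subset I$,
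$$c\lambda|Z|\le\mathbb P(g_vX_{n-1}\in Z)+\tau.\tag{5.3}$$
Averaging in $v$ gives the same bound with $X_n$ in place of $g_vX_{n-1}$.

*Two approximate symmetries.* Let $V_1=\cos^2\theta$ and $V_2=\sin^2\theta$. Let $\Phi_i^r$ be the flow of $V_i\partial_\theta$. Thus $\Phi_1^r$ adds $r$ to $\tan\theta$, and $\Phi_2^r$ subtracts $r$ from $\cot\theta$. Put $\psi_i=\log(\sigma/V_i)$, so that $|\psi_i|\le C/\lambda$ on $I$. We claim that there are $s_i$ with $c\lambda\le|s_i|\le2\lambda$ and
$$\int_{I\cap\Phi_i^{-s_i}I}|\psi_i\circ\Phi_i^{s_i}-\psi_i|\le C\tau\lambda^{-2},\qquad i=1,2.\tag{5.4}$$

The law $\mu$ gives mass at least $c$ to each of two sets at distance at least $c$. So there are values $a,b$ of $v_n$ with $|a-b|\ge c$, conditional on each of which $\sigma$ fails with probability at most $C\tau$. By (5.1), $Y_n/\cos^2X_n$ does not depend on $v_n$. Hence
$$|\psi_1(g_aX_{n-1})-\psi_1(g_bX_{n-1})|\le C\tau$$
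except with probability $C\tau$. Now $g_b=\Phi_1^{\lambda(a-b)}g_a$. By (5.3), the exceptional points of $I$ have measure at most $C\tau/\lambda$. This proves (5.4) for $i=1$.

Similarly, choose values $a,b$ of $v_{n+1}$ with $|a-b|\ge c$, conditional on each of which $\tilde\sigma$ fails with probability at most $C\tau$. Put $R=\tilde\sigma/V_1-1$. By (5.1) and (2.1), for $v\in\{a,b\}$,
$$|\sigma(X_n)-R(g_vX_n)\sin^2X_n|\le C\tau$$
except with probability $C\tau$. By (5.3), outside a subset of $I$ of measure $C\tau/\lambda$, we have $R\circ g_v>0$ and $|\psi_2-\log R\circ g_v|\le C\tau$. Since $g_b^{-1}g_a=\Phi_2^{\lambda(b-a)}$, this proves (5.4) for $i=2$.

*The contradiction.* Choose a smooth $\chi\ge0$ supported in the middle third of $I$, with $\int\chi\ge c\ell$ and $|\chi^{(j)}|\le C_j\ell^{-j}$. For $|r|\le800\lambda$, define
$$\Upsilon_i(r)=\int\frac\chi{V_i}\,\psi_i\circ\Phi_i^r=\int\psi_i\cdot\Big(\frac\chi{V_i}\circ\Phi_i^{-r}\Big)(\Phi_i^{-r})'.$$
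The second expression shows that $\Upsilon_i$ is smooth, with
$$\Upsilon_i'(0)=-\int\psi_i\chi',\qquad|\Upsilon_i^{(j)}|\le C_j\lambda^{-3}\ell^{-j}.$$
By (5.4), $|\Upsilon_i(js_i)-\Upsilon_i(0)|\le C\tau\lambda^{-4}$ for $0\le j\le400$. Polynomial interpolation at these 401 points gives
$$|s_i\Upsilon_i'(0)|\le C\tau\lambda^{-4}+C\lambda^{-3}(\lambda/\ell)^{401}\le C\lambda^5.$$
Thus $|\int(\psi_1-\psi_2)\chi'|\le C\lambda^4$. But $\psi_1-\psi_2=\log\tan^2\theta$, and $\sin2\theta$ has constant sign on $I$. So
$$\Big|\int(\psi_1-\psi_2)\chi'\Big|=\int\frac{4\chi}{|\sin2\theta|}\ge c\lambda^{0.98},$$
a contradiction. ∎

## 6. Iteration over scales

Fix $n$ as in Lemma 3, and put $m=\lceil\lambda^{-16}\rceil$.

**Proposition 4.** *For all integers $k\ge1$ and $t\ge km$, and every Borel function $\sigma$,*
$$\mathbb P\big(|Y_t-\sigma(X_t)|\le\tfrac\tau4e^{-2km}\big)\le3\exp(\eta t-c\tau^2k).$$

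**Proof.** An accurate prediction of $Y_t$ yields predictions at $k$ earlier times. We show that they are unlikely all to succeed.

*Time reversal.* Define a second law $\mathbb Q=\mathbb Q_t$ on paths of length $t$. Sample $X_t$ with density $h$. Then, for $j=t,\dots,1$, sample $v_j$ from $w(X_j,v)\mu(dv)$, where
$$w(\theta,v)=\frac{(g_v^{-1})'(\theta)\,h(g_v^{-1}\theta)}{Lh(\theta)},$$
and put $X_{j-1}=g_{v_j}^{-1}X_j$. Changing variables from $X_0$ to $X_t$ gives
$$\frac{d\mathbb P}{d\mathbb Q}=\prod_{j=1}^t\frac{Lh(X_j)}{h(X_j)}\le e^{\eta t}.\tag{6.1}$$

*One block.* Let $\omega:\mathbb R\to[0,1]$ be $(2/\tau)$-Lipschitz, equal to $1$ on $[-\tau/2,\tau/2]$ and to $0$ outside $[-\tau,\tau]$. Define
$$\gamma(\theta)=\sup_{y\in\mathbb R}\mathbb E_{\mathbb Q_n}[\omega(Y_n-y)\mid X_n=\theta].$$
The supremum can be restricted to rational $y$, so a Borel choice of $y$ nearly attains it. Lemma 3 and (6.1) give $\int\gamma h\le1-e^{-\eta n}\tau$.

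The function $\gamma$ is $e^{Cn}$-Lipschitz. Indeed, for fixed $v_1,\dots,v_n$, the derivatives of each $X_j$ and of $Y_n$ with respect to $X_n$ are at most $e^{Cn}$. Also $|\partial_\theta\log w|\le C\exp(2\lambda^{-1/2})$ by Proposition 1(ii).

Using (4.1) to compare with a chain started from $h$, we obtain under $\mathbb P$
$$\mathbb E[\gamma(X_{j+m})\mid\mathcal F_j]\le e^{\eta m}\int\gamma h+Ce^{Cn}\kappa_m\le1-0.9\tau.\tag{6.2}$$

*The contribution of earlier sites.* For $j\ge n$, write $Y_j=S_j+Z_j$, where
$$S_j=\sum_{i=j-n+1}^jD_{i,j}\cos^2X_i,\qquad Z_j=D_{j-n,j}Y_{j-n}.$$
Put $U_j=1+Y_j^{1/2}$ and $\Lambda=\exp(\lambda^{-12})$, so that $\kappa_m\le\Lambda^{-2}$. By (5.2),
$$\mathbb E[U_{j+m}\mid\mathcal F_j]\le1+e^{2/\lambda}+\Lambda^{-2}U_j\le e^{3/\lambda}U_j\,\Lambda^{-\mathbf 1\{U_j>\Lambda\}}.\tag{6.3}$$
Likewise $\mathbb E[Z_{j+m}^{1/2}\mid\mathcal F_j]\le\sum_{r\ge n}\kappa_r+\Lambda^{-2}U_j$, and $\sum_{r\ge n}\kappa_r\le\exp(2/\lambda-\lambda^{-2})$. Hence
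$$\mathbb P(Z_{j+m}>\tau/4\mid\mathcal F_j)\le0.1\tau+\mathbf 1\{U_j>\Lambda\}.\tag{6.4}$$

*Counting successful predictions.* Put $\hat Y_t=\sigma(X_t)$, and define $\hat Y_j$ by running the first recursion in (5.1) backwards. Then $\hat Y_j$ is determined by $(X_t,v_{j+1},\dots,v_t)$, and
$$Y_t-\hat Y_t=D_{j,t}(Y_j-\hat Y_j),\qquad D_{j,t}\ge e^{-2(t-j)}.$$

Let $t_i=t-(k-i)m$. On the event in the proposition, $|Y_{t_i}-\hat Y_{t_i}|\le\tau/4$ for $1\le i\le k$. So for each $i$, either $\omega(S_{t_i}-\hat Y_{t_i})=1$ or $Z_{t_i}>\tau/4$. Thus $\Sigma_1+\Sigma_2+\Sigma_3\ge k$, where
$$\begin{aligned}
\Sigma_1&=\sum_{i=1}^k\big[\omega(S_{t_i}-\hat Y_{t_i})-\gamma(X_{t_i})\big],\\
\Sigma_2&=\sum_{i=1}^k\big[\gamma(X_{t_i})+\mathbf 1\{Z_{t_i}>\tau/4\}-\mathbf 1\{U_{t_{i-1}}>\Lambda\}\big],\\
\Sigma_3&=\sum_{i=1}^k\mathbf 1\{U_{t_{i-1}}>\Lambda\}.
\end{aligned}$$

Under $\mathbb Q$, reveal the path backwards. The $i$-th term of $\Sigma_1$ has nonpositive conditional mean at time $t_i$, by the definition of $\gamma$ and the Markov property. It is determined by time $t_i-n\ge t_{i-1}$. Azuma's inequality and (6.1) give
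$$\mathbb P(\Sigma_1\ge\tau k/4)\le e^{\eta t-c\tau^2k}.$$

Under $\mathbb P$, the $i$-th term of $\Sigma_2$ has conditional mean at most $1-0.8\tau$ given $\mathcal F_{t_{i-1}}$, by (6.2) and (6.4). Azuma's inequality gives
$$\mathbb P(\Sigma_2\ge(1-\tau/2)k)\le e^{-c\tau^2k}.$$

Finally, iterating (6.3) gives $\mathbb E[U_t\Lambda^{\Sigma_3}]\le e^{3(k+1)/\lambda}$. Since $U_t\ge1$ and $\tau\log\Lambda=\lambda^{-2}$,
$$\mathbb P(\Sigma_3\ge\tau k/4)\le e^{-k}.$$

At least one of these three events occurs when $\Sigma_1+\Sigma_2+\Sigma_3\ge k$. ∎

## 7. Proof of part (b)

Fix a smooth even function $\varphi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For dyadic $\delta$, let $P_\delta$ multiply the Fourier mode $e^{2ij\theta}$ by $\varphi(\delta j)-\varphi(2\delta j)$. Only modes with $1/(2\delta)\le|j|\le2/\delta$ survive. The convolution kernel $k_\delta$ satisfies
$$\|k_\delta\|_1\le C,\qquad\|k_\delta'\|_\infty\le C\delta^{-2},\qquad\|k_\delta(\cdot-a)-k_\delta\|_1\le C\min(1,|a|/\delta).\tag{7.1}$$

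Put $\beta=\lambda^{37}$ and $\eta'=10\lambda^{-3}\eta$. We prove that
$$\sup_{E\in J}\|P_\delta\nu_E\|_\infty\le C_\lambda\delta^{-\eta'},\qquad\int_J\|P_\delta\nu_E\|_1\,dE\le C_\lambda\delta^\beta.\tag{7.2}$$
We may assume that $\delta$ is small in terms of $\lambda$. Fix $E\in J$, and set
$$t=\lceil10\lambda^{-3}\log(1/\delta)\rceil,\qquad(X,Y)=(X_t,Y_t).$$
Then $\kappa_t\le C_\lambda\delta^{10}$. The density $f=L^th$ of $X$ is at most $C_\lambda\delta^{-\eta'}$. The first bound in (7.2) now follows from (4.1) and (7.1).

*A collision estimate.* Apply Proposition 4 with $k=\lfloor\log(1/\delta)/(10m)\rfloor$. Then $\frac\tau4e^{-2km}\ge\frac\tau4\delta^{1/5}\ge2\delta^{1/4}$. So the function
$$q(\theta)=\sup_{y\text{ rational}}\mathbb P(|Y-y|\le2\delta^{1/4}\mid X=\theta)$$
satisfies $\int qf\le C_\lambda\delta^{c\lambda^{36}-\eta'}$. For an independent copy $(\tilde X,\tilde Y)$ of $(X,Y)$, we obtain
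$$\begin{aligned}
\mathbb P\big(d(X,\tilde X)\le\delta,\ |Y-\tilde Y|\le\delta^{1/4}\big)&\le\int q(\theta)f(\theta)\,\mathbb P(d(\tilde X,\theta)\le\delta)\,d\theta\\
&\le C_\lambda\delta^{1+c\lambda^{36}-2\eta'}\le C_\lambda\delta^{1+2\beta}.
\end{aligned}\tag{7.3}$$
The last inequality holds because $\eta'$ is smaller than any fixed power of $\lambda$.

*Projections.* Let $\Phi(j,u)=\mathbb Ee^{-2i(jX+uY)}$. Convolve the law of $(X,Y)$ with the uniform probability measure on the box $\{|\theta|\le\delta/10,\ |y|\le\delta^{1/4}/10\}$. The squared $L^2$ norm of the result is at most $C\delta^{-5/4}$ times the probability in (7.3). The Fourier transform of the box measure is at least $c$ for $|j|\le2/\delta$ and $|u|\le2\delta^{-1/4}$. Plancherel's theorem gives
$$\sum_{|j|\le2/\delta}\ \int_{|u|\le2\delta^{-1/4}}|\Phi(j,u)|^2\,du\le C_\lambda\delta^{-1/4+2\beta}.$$

Let $\tilde\nu_s$ be the law of $X+sY$ modulo $\pi$. Its Fourier coefficients are $\Phi(j,js)$. Substituting $u=js$ and using $|j|\ge1/(2\delta)$, we get
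$$\int_{|s|\le\delta^{3/4}}\|P_\delta\tilde\nu_s\|_2^2\,ds\le C_\lambda\delta^{3/4+2\beta}.\tag{7.4}$$

*Linearization in the energy.* Let $E+s\in J$. Let $X_j^s$ be the chain at energy $E+s$ with the same $X_0$ and the same potential. Represent $X_j^s-X_j$ by $\Delta_j\in(-\pi/2,\pi/2]$. Change the energy at one site at a time. Each change moves the phase at that site by at most $|s|$, so (4.1) gives
$$\mathbb E|\Delta_j|^{1/2}\le C|s|^{1/2}\sum_{r\ge0}\kappa_r\le C_\lambda|s|^{1/2}.\tag{7.5}$$

By Taylor's theorem,
$$\Delta_j=D_{j-1,j}\Delta_{j-1}+s\cos^2X_j+r_j,\qquad|r_j|\le C(\Delta_{j-1}^2+s^2).$$
The bound on $r_j$ holds trivially when $\Delta_{j-1}$ or $s$ is not small. Thus $\Delta_t-sY=\sum_jD_{j,t}r_j$, with $r_j$ measurable for $\mathcal F_j$. By (5.2) and (7.5),
$$\mathbb E|\Delta_t-sY|^{1/4}\le\sum_j\kappa_{t-j}^{1/2}\,\mathbb E|r_j|^{1/4}\le C_\lambda|s|^{1/2}.$$

The law of $X_t^s$ is within $C\kappa_t$ of $\nu_{E+s}$ in $W_1$. So for $|s|\le\delta^{3/4}$, (7.1) gives
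$$\|P_\delta(\nu_{E+s}-\tilde\nu_s)\|_1\le C\kappa_t/\delta+C_\lambda\delta^{-1/4}|s|^{1/2}\le C_\lambda\delta^{1/8}.$$
Combining this with (7.4) and Cauchy–Schwarz,
$$\int_{J\cap[E-\delta^{3/4},\,E+\delta^{3/4}]}\|P_\delta\nu_{E'}\|_1\,dE'\le C_\lambda\delta^{3/4+\beta}.$$
Covering $J$ by $C\delta^{-3/4}$ such intervals completes the proof of (7.2).

*Integrability.* Since $2p\eta'=20\lambda^{-3}\exp(-\lambda^{-1/4})\le\beta/2$, (7.2) gives
$$\int_J\int_{\mathbb T}|P_\delta\nu_E|^{2p}\,d\theta\,dE\le C_\lambda\delta^{\beta/2}.$$
The dyadic decomposition of $\nu_E$ therefore converges absolutely in $L^{2p}(J\times\mathbb T)$. Its sum is the density of $\nu_E$ for almost every $E$.

*The exceptional energies.* Let $\mathcal E_\delta=\{E\in J:\|P_\delta\nu_E\|_1>\delta^{\beta/8}\}$. Outside $\limsup_{\delta\to0}\mathcal E_\delta$, the decomposition converges in $L^1(\mathbb T)$, so $\nu_E$ has a density.

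Letting $j\to\infty$ in (7.5) and using (7.1),
$$\|P_\delta(\nu_E-\nu_{E'})\|_1\le C_\lambda(|E-E'|/\delta)^{1/2}.$$
So $\|P_\delta\nu_E\|_1\ge\frac12\delta^{\beta/8}$ on the $\delta^{1+\beta/3}$-neighbourhood of $\mathcal E_\delta$ in $J$. By (7.2), this neighbourhood has measure at most $C_\lambda\delta^{7\beta/8}$. Hence $\mathcal E_\delta$ can be covered by $C_\lambda\delta^{-1+\beta/2}$ intervals of length $\delta$. The limsup set has Hausdorff dimension at most $1-\beta/2\le1-\lambda^{38}$. ∎

## 8. Proof of part (a)

We use the following inequality. Exact formulas of this type appear in [DGK]; here is a direct proof of what we need.

**Lemma 5.** *If $\delta>0$ and $E,E+\delta\in J$, then*
$$\mathcal N(E+\delta)-\mathcal N(E)\le(\nu_{E+\delta}\otimes\nu_E)\{(\theta,\theta'):d(\theta,\tfrac\pi2-\theta')\le\delta\}.$$

**Proof.** Let $H^{(k)}=H_n-E-\delta\mathbf 1_{\{1,\dots,k\}}$. From $H^{(k-1)}$ to $H^{(k)}$, the number of negative eigenvalues increases by at most one. If it increases, then $H^{(k)}+s\mathbf 1_{\{k\}}$ has a nonzero null vector $u$ for some $s\in[0,\delta]$. Put $u_0=u_{n+1}=0$.

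Let $\theta_-$ be the direction of $A_{v_k}\cdots A_{v_1}(1,0)^{\mathsf T}$ at energy $E+\delta$. Solving from the left shows that the direction of $(u_{k+1},u_k)$ is within $\delta$ of $\theta_-$.

Let $\theta_+$ be the direction of $A_{v_{k+1}}\cdots A_{v_n}(1,0)^{\mathsf T}$ at energy $E$. Solving from the right shows that $(u_k,u_{k+1})$ has direction $\theta_+$. Therefore $d(\theta_-,\pi/2-\theta_+)\le\delta$.

The angles $\theta_-$ and $\theta_+$ are independent. Their laws tend to $\nu_{E+\delta}$ and $\nu_E$ as $k$ and $n-k$ tend to infinity. Sum the probabilities over $k$, divide by $n$, and apply the portmanteau theorem to the closed set in the statement. ∎

By Lemma 5 and Cauchy–Schwarz, for almost every $E$ with $E,E+\delta\in J$,
$$0\le\frac{\mathcal N(E+\delta)-\mathcal N(E)}{\delta}\le C\|f_{E+\delta}\|_2\|f_E\|_2.$$
The measure $d\mathcal N$ is supported in $[-2-\lambda,2+\lambda]$. So for $\delta<\lambda$, the quotient vanishes unless both $E$ and $E+\delta$ lie in $J$. By part (b),
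$$\sup_{0<\delta<\lambda}\Big\|\frac{\mathcal N(\cdot+\delta)-\mathcal N}{\delta}\Big\|_{L^p(\mathbb R)}\le C\Big(\int_J\|f_E\|_2^{2p}\,dE\Big)^{1/p}<\infty.$$

These difference quotients converge to $d\mathcal N$ as distributions. Since $1<p<\infty$, a subsequence converges weakly in $L^p$. Hence the measure $d\mathcal N$ is absolutely continuous, with density in $L^p(\mathbb R)$. ∎
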